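\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{conventions}{Notations and conventions}
\newtheorem*{structure}{Structure of the paper}

\numberwithin{equation}{section}

\DeclareMathOperator{\Bs}{Bs}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
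\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}

\title[Fano varieties of large index and weighted complete intersections]{Smooth Fano varieties of large index \\ and weighted complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

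\begin{document}

\begin{abstract}
Let \(X\) be a smooth Fano variety of dimension \(n\) with fundamental divisor \(H\). We prove that \(X\) is a weighted complete intersection if \(n \geqslant 6 \coind(X) + 4\) and \(h^0(X, H) \geqslant n + 1\). The second condition holds, for instance, when \(\vert H \vert\) is base-point free. We obtain the same conclusion if \(n \geqslant 8 \coind(X) + 4\) and \(h^0(X, H) = n\).

We also prove a Barth-type theorem for smooth Fano varieties of large index, which needs no assumption on \(\vert H \vert\).
\end{abstract}

\maketitle

\section{Introduction}

Let \(X\) be a smooth complex Fano variety. Write \(-K_X = i_X H\) in \(\Pic(X)\) with \(i_X\) as large as possible. Then \(i_X\) is the \emph{index} of \(X\), the class \(H\) is its \emph{fundamental divisor}, and \(\coind(X) = \dim(X) + 1 - i_X\) is its \emph{coindex}. A complete classification is known up to coindex 3, and it has the following consequence.

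\begin{theorem}[{\cite{KO73,Fuj90,Muk89,Mel99}}]\label{theorem:classical}
A smooth Fano variety of coindex at most \(3\) and dimension greater than \(10\) is a weighted complete intersection.
\end{theorem}

Weighted complete intersections of given coindex are well understood. Consider smooth well-formed Fano weighted complete intersections of dimension at least 2 which are not intersections with linear cones. Przyjalkowski and Shramov~\cite{PS20} showed that their \emph{variance} \(\var(X) = \coind(X) - \codim(X)\) is non-negative. Ovcharenko arranged their families into \emph{series} and \emph{semi-series}. A semi-series is obtained from a single family by adding variables of weight 1, and in a series one may also add quadratic equations.

\begin{theorem}[{\cite{Ovc23}}]\label{theorem:series}
There are only finitely many series and semi-series of any given variance.
\end{theorem}

To turn this into a classification of Fano varieties, one has to know when a Fano variety is a weighted complete intersection. This is a relative of Hartshorne's conjecture on subvarieties of small codimension~\cite{Har74}, and one expects a condition which is linear in the coindex. Suppose that \(H\) is very ample and generates \(\Pic(X)\). Ionescu and Russo~\cite{IR13} observed that Hartshorne's conjecture would force \(X\) to be a complete intersection as soon as \(\dim(X) \geqslant 3 \coind(X) + 2\). They proved this when \(X\) is cut out by quadrics, using the criteria of Faltings~\cite{Fal81} and Bertram--Ein--Lazarsfeld~\cite{BEL91}. These criteria require an embedding together with a bound on the number or the degrees of the equations.

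Our main result gives a linear bound, and it requires neither an embedding nor any information on equations.

\begin{theorem}[see Subsection~\ref{subsection:proofs}]\label{theorem:main}
Let \(X\) be a smooth Fano variety of dimension \(n\) with fundamental divisor \(H\). Assume that one of the following conditions holds:
\begin{enumerate}
\item \(n \geqslant 6 \coind(X) + 4\), and \(h^0(X, H) \geqslant n + 1\);
\item \(n \geqslant 8 \coind(X) + 4\), and \(h^0(X, H) = n\).
\end{enumerate}
Then \(X\) is a smooth well-formed weighted complete intersection, and \(H\) is the class of \(\cO_X(1)\).
\end{theorem}

Here a degree is allowed to coincide with a weight, as happens for a double cover of a quadric branched in a quartic section. An ample base-point free linear system has dimension at least \(n\), so we obtain the following.

\begin{corollary}\label{corollary:free}
Let \(X\) be a smooth Fano variety such that \(\vert H \vert\) is base-point free, and \(i_X \geqslant (5 \dim(X) + 10) / 6\). Then \(X\) is a weighted complete intersection.
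\end{corollary}

By Kodaira vanishing \(h^0(X, H) = \chi(X, H)\), so the hypotheses of Theorem~\ref{theorem:main} are invariant under deformation. Mori~\cite{Mor75} showed that a smooth limit of hypersurfaces can be a weighted complete intersection which is not a hypersurface (see also~\cite{OS20}). In our range every smooth limit of complete intersections is of this kind.

\begin{corollary}[see Subsection~\ref{subsection:proofs}]\label{corollary:deformations}
The following assertions hold.
\begin{enumerate}
\item Consider a smooth projective family over a connected base. Assume that one fibre is a complete intersection of multidegree \((d_1, \ldots, d_c)\) in \(\PP^{n + c}\), where \(n \geqslant 6 \sum (d_j - 1) + 4\). Then every fibre is a weighted complete intersection.
\item A variety \(X \not\simeq \PP^n\) satisfying the hypotheses of Theorem~\ref{theorem:main} deforms to a member of a series or a semi-series of variance less than \(\coind(X)\). Hence the number of deformation classes of such varieties of given dimension and coindex is bounded in terms of the coindex alone.
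\end{enumerate}
\end{corollary}

We derive Theorem~\ref{theorem:main} from a criterion which allows sections of arbitrary degrees. Put \(R(X) = \bigoplus_{k \geqslant 0} H^0(X, k H)\).

\begin{theorem}[see Subsection~\ref{subsection:proofs}]\label{theorem:weighted}
Let \(X\) be a smooth Fano variety, and let \(y_0, \ldots, y_N \in R(X)\) be homogeneous elements of positive degrees \(a_0, \ldots, a_N\). Assume that the morphism \(\Spec(R(X)) \rightarrow \mathbb{A}^{N + 1}\) which they define is unramified outside a closed subset of codimension at least \(2\). Put \(b = \sum a_i - i_X\). If
\[
\dim(X) \geqslant 2 b + 2 \coind(X) + 2,
\]
then \(R(X)\) is a complete intersection, and \(X\) is a smooth well-formed weighted complete intersection.
\end{theorem}

The elements \(y_i\) may have common zeros, and they need not generate \(R(X)\) or its field of fractions. If \(X\) is a weighted complete intersection and the \(y_i\) are its coordinates, then \(b\) is the sum of the degrees of its equations.

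The topological input is an analogue of Barth's theorem~\cite{Bar70} in which the coindex takes the place of the codimension.

\begin{theorem}[see Section~\ref{section:barth}]\label{theorem:barth}
Let \(X\) be a smooth Fano variety of dimension \(n \geqslant 3 \coind(X) + 1\). Then \(H^j(X, \QQ) \simeq H^j(\PP^n, \QQ)\) for all \(j \leqslant n - 2 \coind(X)\).
\end{theorem}

\begin{remark}
The bounds in Theorem~\ref{theorem:main} have the right order of growth. For \(m \geqslant 5\) the Grassmannian \(X = \Gr(2, m)\) is not a weighted complete intersection, and \(\dim(X) = 2 \coind(X) + 2\). We do not expect the constants 6 and 8 to be optimal. In Theorem~\ref{theorem:barth} one cannot take \(j = n - 2 \coind(X) + 2\), as the spinor tenfold and the Cayley plane show.
\end{remark}

\begin{remark}
We do not know how to remove the assumption on \(h^0(X, H)\) from Theorem~\ref{theorem:main} while keeping a linear bound. The assumption fails for some weighted complete intersections, such as \(X_{6, 6} \subset \PP(1^{(n - 1)}, 2^{(2)}, 3^{(2)})\). Theorem~\ref{theorem:weighted} reduces the remaining case to the existence of enough sections of small degrees.
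\end{remark}

Let us outline the proof of Theorem~\ref{theorem:weighted}. The tangent bundle of the punctured cone over \(X\) descends to a vector bundle \(\cT\) on \(X\). It is enough to present \(\cT\) as the kernel of a surjection between sums of line bundles. We build these sums one degree at a time, starting from the top. At each step we have to extend a section of a vector bundle from a single line to all of \(X\). The obstruction to transporting such a section along another line lies in a bundle of rank at most \(b\). Its top Chern class is non-zero, so the section reaches a general point of \(X\). The Riemann--Roch theorem then shows that the right number of line bundles has been used, which keeps the top Chern class non-zero at the next step.

\begin{structure}
Section~\ref{section:preliminaries} collects facts on lines, cones of lines, and the bundle \(\cT\). Theorem~\ref{theorem:barth} is proved in Section~\ref{section:barth}. In Section~\ref{section:fundamental} we construct the sections needed to apply Theorem~\ref{theorem:weighted} in the situation of Theorem~\ref{theorem:main}. In Section~\ref{section:chern} we compute the Chern character of \(\cT\). In Section~\ref{section:resolution} we resolve \(\cT\) by line bundles and finish the proofs. Appendix~\ref{section:criterion} contains the algebraic criterion used in the last step.
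\end{structure}

\begin{conventions}
The ground field is \(\CC\), and singular cohomology has rational coefficients. We put \(n = \dim(X)\), \(r = i_X\), and \(\kappa = \coind(X) = n + 1 - r\). We write \(\cF(k)\) for the twist of a sheaf \(\cF\) by \(k H\), and we often omit pull-backs. A class in \(H^*(X)\) is \emph{standard} if it is a polynomial in \(H\).

If \(\kappa = 0\), then \(X \simeq \PP^n\) by~\cite{KO73}, and there is nothing to prove. The hypotheses of each of our theorems imply \(n \geqslant 3 \kappa + 1\) (for Theorem~\ref{theorem:weighted} see~\eqref{equation:bounds}). So from now on we assume that \(\kappa \geqslant 1\) and \(n \geqslant 3 \kappa + 1\). Then \(r > n / 2 + 1\), and \(\Pic(X) = \ZZ H\) by~\cite{Wis90}.
\end{conventions}

\section{Preliminaries}\label{section:preliminaries}

\subsection{Lines}

A \emph{line} is a morphism \(\ell \simeq \PP^1 \rightarrow X\) of \(H\)-degree 1, considered up to reparametrisation. It need not be an embedding, and restriction to a line always means pull-back. Lines with a marked point have no automorphisms and no degenerations, so they are parametrised by a projective scheme \(\cU\). We denote by \(K_y\) the fibre of the evaluation map \(\cU \rightarrow X\) over \(y\).

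\begin{lemma}[{see~\cite[II.1.2, II.3, IV.4.14, V.1.6]{Kol96}}]\label{lemma:lines}
The following assertions hold.
\begin{enumerate}
\item Any two points of \(X\) are joined by a chain of lines.
\item Every component of \(\cU\) has dimension at least \(n + r - 2\). Hence every component of every \(K_y\) has dimension at least \(r - 2\).
\item For a general point \(x \in X\) the scheme \(K_x\) is smooth of dimension \(r - 2\).
\item A general line in a covering component avoids a given closed subset of codimension \(2\), and meets a given reduced divisor transversally.
\end{enumerate}
\end{lemma}

\begin{notation}
A morphism \(S \rightarrow \cU\) defines a \(\PP^1\)-bundle \(q \colon P_S \rightarrow S\) with a section \(\sigma\) and a morphism \(p \colon P_S \rightarrow X\). We write \(P_y\) for \(P_{K_y}\). Define classes in \(\Pic(S)\) by \(u = \sigma^* H\) and \(\psi = \sigma^* \cO(-\sigma)\). The class \(H - \sigma\) is trivial on the fibres of \(q\), and restricting it to \(\sigma\) we find
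\begin{equation}\label{equation:H}
H = \sigma + u + \psi.
\end{equation}
If \(S\) maps to \(K_y\), then \(u = 0\). In this case any section \(\tau\) of \(q\) disjoint from \(\sigma\) satisfies \(\tau \sim H\) and \(\tau^* H = \psi\).
\end{notation}

\begin{lemma}\label{lemma:psi}
For any \(y \in X\) the class \(\psi\) is ample on \(K_y\), and every curve contracted by \(P_y \rightarrow X\) lies in \(\sigma\). In particular, each component of \(P_y\) maps onto a subvariety of dimension at least \(r - 1 = n - \kappa\).
\end{lemma}

\begin{proof}
The lines parametrised by a complete curve in \(K_y\) sweep out a surface. On the corresponding ruled surface we have \(0 < H^2 = \deg(\psi)\). So by~\eqref{equation:H} the class \(H\) is positive on any curve in \(P_y\) which does not lie in \(\sigma\). Now take a very ample divisor in \(X\) not containing \(y\). Its preimage in \(P_y\) is finite over \(X\), and it is finite and surjective over \(K_y\). On this preimage \(\psi = H\), so \(\psi\) is ample.
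\end{proof}

\begin{lemma}\label{lemma:GRR}
Let \(S \rightarrow \cU\) be a morphism from a smooth projective variety, and put \(v = u + \psi\). For any power series \(f\) we have
\[
q_* \left( f(H) \, e^{-\sigma} \td(T_q) \right) = \frac{f(v) - f(u)}{1 - e^{u - v}}.
\]
\end{lemma}

\begin{proof}
By linearity it is enough to take \(f(H) = e^{a H}\) with \(a \in \ZZ_{> 0}\). By the Grothendieck--Riemann--Roch theorem the left side is then the Chern character of \(q_* \cO(a H - \sigma)\). Filtering this bundle by the order of vanishing along \(\sigma\), we get line bundles of classes \(a u + l \psi\) for \(1 \leqslant l \leqslant a\). The sum of their exponentials is the right side.
\end{proof}

\subsection{Cones of lines}

We use mixed Hodge modules and the decomposition theorem~\cite{BBD82,Sai90}. The intersection complex \(\IC_Z\) is normalised to be the constant sheaf in degree 0 on the smooth locus. Thus it is pure of weight 0, and it lies in perverse degree \(\dim(Z)\).

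\begin{definition}\label{definition:cone}
Let \(T \rightarrow X\) be a morphism from a projective variety, and let \(U\) be a normal irreducible variety which is finite over \(T \times_X \cU\). The \emph{cone} \(C_U\) is defined by the Stein factorisation
\(
P_U \rightarrow C_U \rightarrow T \times X.
\)
Its \emph{vertex} \(T' \subset C_U\) is the image of \(\sigma\). We denote by \(\theta\) the class \(H - u\) on \(C_U\), where \(H\) comes from the second factor, and \(u\) comes from \(T\).
\end{definition}

The vertex is finite over \(T\), and \(\theta\) is relatively ample over \(T\). By Lemma~\ref{lemma:psi} we have \(C_U \setminus T' \simeq P_U \setminus \sigma\).

\begin{lemma}\label{lemma:divisible}
Let \(j < \codim(T')\). If the image of a class \(\xi \in \IH^j(C_U)\) in \(\Gr^W_j H^j(T', \IC_{C_U} \vert_{T'})\) is zero, then \(\xi \in \theta \cdot \IH^{j - 2}(C_U)\).
\end{lemma}

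\begin{proof}
In degrees less than \(\codim(T')\) we have
\(
\IH^*(C_U) = \IH^*(P_U \setminus \sigma) = \IH^*(U),
\)
because \(P_U \setminus \sigma\) is an \(\mathbb{A}^1\)-bundle over \(U\). By~\eqref{equation:H} this identifies \(\theta\) with \(\psi\).

The group \(\IH^j(C_U)\) is pure of weight \(j\), so by strictness the restriction of \(\xi\) to \(T'\) is zero. Then \(\xi\) vanishes in a neighbourhood of \(T'\), hence in a punctured tubular neighbourhood of \(\sigma\). The latter retracts onto a circle bundle over \(U\) with Euler class \(-\psi\). The Gysin sequence shows that \(\xi\) is divisible by \(\psi\).
\end{proof}

We also need the following form of the hard Lefschetz theorem.

\begin{lemma}\label{lemma:HL}
Let \(\pi \colon Z \rightarrow T\) be a morphism of projective schemes, and let \(\theta\) be a relatively ample class. Let \(\cK\) be a bounded complex of mixed Hodge modules on \(Z\) of weights at most \(0\), concentrated in perverse degrees at least \(m\). Then
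\[
\theta \colon \Gr^W_j H^j(Z, \cK) \rightarrow \Gr^W_{j + 2} H^{j + 2}(Z, \cK)
\]
is injective for \(j < m - \dim(T)\).
\end{lemma}

\begin{proof}
The weights of \(H^j(Z, \cK)\) are at most \(j\). Hence \(\Gr^W_j H^j\) takes a distinguished triangle of complexes of weights at most 0 to a left exact sequence. Using perverse truncations and weight filtrations, we may therefore assume that \(\cK = M[-i]\), where \(M\) is a pure Hodge module, and \(i \geqslant m\).

The perverse Leray filtration on \(H^{j - i}(Z, M)\) has graded pieces \(H^{j - i - s}(T, {}^p\mathcal{H}^s \pi_* M)\). Such a piece vanishes unless \(j - i - s \geqslant -\dim(T)\), which forces \(s < 0\). For \(s < 0\) the map \(\theta \colon {}^p\mathcal{H}^s \pi_* M \rightarrow {}^p\mathcal{H}^{s + 2} \pi_* M\) is a split injection, by the relative hard Lefschetz theorem and semisimplicity. The assertion follows.
\end{proof}

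Restriction to a closed subset preserves the property of having weights at most 0. If the subset is locally defined by \(n\) equations, then restriction lowers perverse degrees by at most \(n\) (see~\cite[4.1.10]{BBD82}). We will apply this to preimages of the diagonal of \(X \times X\).

\subsection{The Atiyah bundle}

The complement of the vertex in \(\Spec(R(X))\) is a \(\CC^*\)-torsor over \(X\). Its tangent bundle descends to the \emph{Atiyah bundle} \(\cT\), which is the extension
\[
0 \rightarrow \cO_X \rightarrow \cT \rightarrow T_X \rightarrow 0
\]
defined by \(c_1(H) \in H^1(X, \Omega^1_X)\). The subsheaf \(\cO_X\) is spanned by the Euler vector field. A section \(y \in H^0(X, a H)\) has a differential \(d y \colon \cT \rightarrow \cO_X(a)\).

By Kodaira vanishing \(H^i(X, \cO_X(k)) = 0\) if \(0 < i < n\), and also if \(i > 0\) and \(k > -r\). Since \(T_X(-k) \simeq \Omega_X^{n - 1}(r - k)\), Akizuki--Nakano vanishing gives
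\begin{equation}\label{equation:nakano}
H^i(X, \cT(-k)) = 0 \quad \text{for } i \geqslant 2 \text{ and } 0 < k < r.
\end{equation}

\section{A Barth-type theorem for Fano varieties of large index}\label{section:barth}

The arguments of this section rest on one observation. Two cones of lines passing through the same point intersect in large dimension, because \(X\) is smooth at that point.

\begin{lemma}\label{lemma:meeting}
Let \(W \subset X\) be an irreducible subvariety of dimension at least \(2 \kappa\). Then every point of \(X\) lies on a line which meets \(W\).
\end{lemma}

\begin{proof}
Suppose that \(y\) lies on a line meeting \(W\), and that \(y'\) is joined to \(y\) by a line. By Lemma~\ref{lemma:lines}(1) it is enough to show that \(y'\) lies on a line meeting \(W\). We may assume that \(y \notin W\).

Let \(U\) be the normalisation of a component of \(p^{-1}(W) \subset P_y\). It is finite over \(K_y\), and \(\dim(U) \geqslant \dim(W) - \kappa \geqslant \kappa\). Consider the cone \(C_U\) with \(T = \{y\}\). The tautological section \(\tau\) of \(P_U\) is disjoint from \(\sigma\), so it is an ample divisor on \(C_U\). It maps into \(W\).

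By Lemma~\ref{lemma:psi} there is a subvariety \(Z \ni y\) of codimension at most \(\kappa\) which is swept out by lines through \(y'\). The preimage of \(Z\) in \(C_U\) contains the vertex, and there it has dimension at least \(\dim(C_U) - \kappa \geqslant 1\). Hence this preimage meets \(\tau\), and \(Z\) meets \(W\).
\end{proof}

Fix a general point \(x \in X\) and a component \(K\) of \(K_x\). Let \(T \subset P_K\) be a component of the preimage of a general very ample divisor. Then \(T\) is smooth of dimension \(r - 2\), it is disjoint from \(\sigma\), and the induced morphism \(g \colon T \rightarrow X\) is finite.

\begin{lemma}\label{lemma:barth-image}
If \(\alpha \in H^j(X)\) and \(j \leqslant n - 2 \kappa\), then \(g^* \alpha\) is a polynomial in \(H\).
\end{lemma}

\begin{proof}
Let \(C = C_K\) be the cone over \(\{x\}\), and let \(o\) be its vertex. Put \(\Phi = C \times_X C\) and \(\cK = (\IC_C \boxtimes \IC_C) \vert_{\Phi}\). The complex \(\cK\) lies in perverse degrees at least \(2 (r - 1) - n = n - 2 \kappa\). For \(\xi \in \IH^j(C)\) denote by \(\delta(\xi)\) the image of \(\xi \boxtimes 1 - 1 \boxtimes \xi\) in \(\Gr^W_j H^j(\Phi, \cK)\). The map \(\delta\) commutes with multiplication by \(H\), and it kills the classes coming from \(X\).

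We claim that for \(j \leqslant n - 2 \kappa\) the condition \(\delta(\xi) = 0\) implies \(\xi \in \QQ[H]\). This is clear for \(j = 0\), so let \(j > 0\). Restricting to the point \((o, o)\) and using the K\"unneth formula, we see that \(\xi\) has zero image in the weight \(j\) part of the stalk of \(\IC_C\) at \(o\). Since \(j < r - 1\), Lemma~\ref{lemma:divisible} gives \(\xi = H \xi'\). Then \(H \delta(\xi') = 0\), so \(\delta(\xi') = 0\) by Lemma~\ref{lemma:HL}. The claim follows by induction on \(j\).

It remains to apply the claim to \(\alpha\), and to restrict to \(T\), which lies in the smooth locus of \(C\).
\end{proof}

\begin{lemma}\label{lemma:barth-kernel}
The map \(g^* \colon H^j(X) \rightarrow H^j(T)\) is injective for \(j \leqslant n - 2 \kappa\).
\end{lemma}

\begin{proof}
We have \(\dim(T) = n - \kappa - 1 \geqslant 2 \kappa\). By Lemma~\ref{lemma:meeting} some component of \(T \times_X \cU\) parametrises lines which cover \(X\). Let \(U\) be its normalisation, and let \(C = C_U\) be the cone, with projections \(\pi \colon C \rightarrow T\) and \(p \colon C \rightarrow X\). By Lemma~\ref{lemma:lines}(2) we have \(\dim(C) \geqslant 2 r - 3\), so the vertex \(T'\) has codimension at least \(r - 1\).

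Put \(\Phi = \{(z, t) \in C \times T \mid p(z) = g(t)\}\) and \(\cK = (\IC_C \boxtimes \QQ_T) \vert_{\Phi}\). The complex \(\cK\) lies in perverse degrees at least \(\dim(C) + \dim(T) - n\). The scheme \(\Phi\) is finite over \(C\), so \(\theta\) is relatively ample for the map \((z, t) \mapsto \pi(z)\). By Lemma~\ref{lemma:HL} multiplication by \(\theta\) is injective on \(\Gr^W_j H^j(\Phi, \cK)\) for \(j < 2 r - 3 - n = n - 2 \kappa - 1\).

We claim that the pull-back \(\IH^j(C) \rightarrow \Gr^W_j H^j(\Phi, \cK)\) is injective for \(j \leqslant n - 2 \kappa\). The inclusion \(T' \subset C\) lifts to \(\Phi\) by \(z \mapsto (z, \pi(z))\). So by Lemma~\ref{lemma:divisible} a class in the kernel has the form \(\theta \xi'\). Then \(\xi'\) is also in the kernel, and it vanishes by induction on \(j\).

If \(g^* \alpha = 0\), then \(p^* \alpha\) vanishes on \(\Phi\), hence in \(\IH^j(C)\). Since \(C\) is projective and \(p\) is surjective, we get \(\alpha = 0\).
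\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:barth}]
By Lemmas~\ref{lemma:barth-image} and~\ref{lemma:barth-kernel} every class of degree at most \(n - 2 \kappa\) is standard.
\end{proof}

\begin{corollary}\label{corollary:meeting}
Assume that \(n \geqslant 4 \kappa\). Let \(W \subset X\) be a subvariety of dimension at least \(\kappa\). Then every point of \(X\) lies on a line which meets \(W\).
\end{corollary}

\begin{proof}
For a general point \(x\) a component of \(P_x\) maps onto a subvariety of codimension \(\kappa\). Its class is a positive multiple of \(H^{\kappa}\), so it meets \(W\). The union of the lines meeting \(W\) is closed, hence it is all of \(X\).
\end{proof}

\section{The fundamental linear system}\label{section:fundamental}

In this section we assume that \(n \geqslant 4 \kappa\). We fix a subspace \(V \subset H^0(X, H)\) of dimension \(s \in \{n, n + 1\}\). For \(y \in X\) let \(V_y \subset V\) be the subspace of sections which vanish to order at least 2 at \(y\). This is the kernel of the differential \(V \rightarrow \cT^{\vee}(1) \vert_y\). Put
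\[
\Pi = \{(y, [\eta]) \in X \times \PP(V) \mid \eta \in V_y\},
\]
where \(\PP(V)\) is the space of one-dimensional subspaces. The first part of the next lemma plays the role of Zak's theorem on tangencies.

\begin{lemma}\label{lemma:tangency}
The following assertions hold.
\begin{enumerate}
\item The fibres of \(\Pi \rightarrow \PP(V)\) have dimension less than \(\kappa\).
\item We have \(\dim(V_y) \leqslant \kappa\) for every \(y \in X\).
\item The base locus \(\Bs(V)\) has dimension at most \(\kappa\).
\end{enumerate}
\end{lemma}

\begin{proof}
A section in \(V_y\) vanishes on every line through \(y\). So (1) follows from Corollary~\ref{corollary:meeting}.

Suppose that \(V_y\) contains a subspace \(V'\) of dimension \(\kappa + 1\). It vanishes on a subvariety \(Z\) of codimension at most \(\kappa\), by Lemma~\ref{lemma:psi}. Hence at each smooth point of \(Z\) some non-zero element of \(V'\) vanishes to order 2. By (1) we get \(n - \kappa \leqslant \dim(Z) \leqslant 2 \kappa - 1\), a contradiction. This proves (2).

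By (2) the tangent space to the base scheme at any point has dimension at most \(n - (s - \kappa) \leqslant \kappa\), which gives (3).
\end{proof}

\begin{lemma}\label{lemma:rank}
We have \(\dim(\Pi) \leqslant s - 2\). Consequently, the map \(V \rightarrow \cT^{\vee}(1) \vert_y\) is injective for general \(y\), and it has rank at least \(n\) outside a subset of codimension \(2\).
\end{lemma}

\begin{proof}
Let \(\Pi'\) be the part of \(\Pi\) lying over \(\Bs(V)\). By Lemma~\ref{lemma:tangency} we have \(\dim(\Pi') \leqslant 2 \kappa - 1\). Suppose that a component \(\Pi_0 \subset \Pi\) has dimension at least \(s - 1\). Then \(\Pi_0 \not\subset \Pi'\).

Let \(\varphi \colon X \dashrightarrow \PP(V^{\vee})\) be the map defined by \(V\). The map \((y, \eta) \mapsto (\varphi(y), \eta)\) sends \(\Pi_0 \setminus \Pi'\) to the incidence variety of points and hyperplanes, which is a contact manifold of dimension \(2 s - 3\). The image is tangent to the contact distribution, because the hyperplane \(\eta\) contains the image of \(d \varphi_y\). So the image has dimension at most \(s - 2\).

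Thus a general point \((y, \eta) \in \Pi_0\) lies on a curve in \(\Pi_0\) along which both \(\varphi\) and \(\eta\) are constant. As \(H\) is ample, the closure of this curve meets \(\Pi'\). Hence the image of \(\Pi_0\) in \(\PP(V)\) is contained in that of \(\Pi'\). Lemma~\ref{lemma:tangency}(1) now gives \(\dim(\Pi_0) \leqslant 3 \kappa - 2 < s - 1\), a contradiction.

It follows that for \(k \geqslant 1\) the locus \(\{y \mid \dim(V_y) \geqslant k\}\) has dimension at most \(s - 1 - k\). The cases \(k = 1\) and \(k = s - n + 1\) give the remaining assertions.
\end{proof}

The missing tangent direction is supplied by a standard application of Nadel vanishing.

\begin{lemma}\label{lemma:nadel}
Let \(y \notin \Bs(V)\) be a point at which \(V \rightarrow \cT^{\vee}(1) \vert_y\) has rank at least \(n\). Then the differentials of the elements of \(V\) and of \(H^0(X, (\kappa + 1) H)\) have no common kernel on \(\cT \vert_y\).
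\end{lemma}

\begin{proof}
Choose \(l_1, \ldots, l_{n - 1} \in V\) which vanish at \(y\) and have independent differentials there. Let \(\mathfrak{p}\) be the ideal sheaf which they generate. Near \(y\) it defines a smooth curve. Let \(\Gamma\) be the closure of this curve, and complete the \(l_i\) to local coordinates by a function \(z\).

For \(m \gg 0\) we have \(h^0(\Gamma, m H) \geqslant m - \mathrm{const}\), and all these sections lift to \(X\). So there is \(w \in H^0(X, m H)\) whose restriction to \(\Gamma\) vanishes at \(y\) to a finite order \(\mu \geqslant 3 m / 4\). Put \(\mathfrak{q} = \mathfrak{p} + (w)\), and consider the multiplier ideal
\[
J = \mathcal{J}(\mathfrak{p}^{n - 1 - \varepsilon} \cdot \mathfrak{q}^{t}), \qquad t = \varepsilon + 2 / \mu, \quad 0 < \varepsilon \ll 1 / m.
\]
The sheaves \(\mathfrak{p}(1)\) and \(\mathfrak{q}(m)\) are globally generated, and \(n - 1 - \varepsilon + t m < n + 2\). As \(K_X + (n + 2) H = (\kappa + 1) H\), Nadel vanishing~\cite[Section~9.4]{Laz04} gives \(H^1(X, J(\kappa + 1)) = 0\).

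In a punctured neighbourhood of \(y\) the ideal \(\mathfrak{q}\) is trivial, and \(\mathfrak{p}\) defines a smooth subvariety of codimension \(n - 1\). So \(J\) is trivial there. Now let \(\nu\) be the monomial valuation with \(\nu(l_i) = \mu\) and \(\nu(z) = 1\). Its log discrepancy is \((n - 1) \mu + 1\), and \(\nu(\mathfrak{p}) = \nu(\mathfrak{q}) = \mu\). Hence any \(f \in J_y\) satisfies \(\nu(f) > (t - \varepsilon) \mu - 1 = 1\). In other words, \(J_y \subset \mathfrak{p} + (z^2)\).

Therefore some section of \((\kappa + 1) H\) is congruent to \(z\) modulo \(\mathfrak{p} + (z^2)\). This section, the \(l_i\), and an element of \(V\) not vanishing at \(y\) have \(n + 1\) independent differentials.
\end{proof}

\begin{corollary}\label{corollary:sections}
A basis of \(V\) together with \(n + 2 - s\) general sections of \((\kappa + 1) H\) defines a morphism from \(\Spec(R(X))\) which is unramified outside codimension \(2\). For these sections the number \(b\) of Theorem~\ref{theorem:weighted} equals \(2 \kappa + 1\) if \(s = n + 1\), and \(3 \kappa + 1\) if \(s = n\).
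\end{corollary}

\begin{proof}
Outside codimension 2 the common kernel of the differentials of \(V\) has dimension at most 1, and Lemma~\ref{lemma:nadel} applies. If \(s = n + 1\), this kernel is zero away from a divisor. If \(s = n\), the same holds after adding one general section. One more general section kills the kernel at the general points of that divisor. Finally, \(b = s + (n + 2 - s)(\kappa + 1) - r\).
\end{proof}

\section{The Chern character of the Atiyah bundle}\label{section:chern}

In this section and the next one we work under the hypotheses of Theorem~\ref{theorem:weighted}.

\begin{notation}
Put \(\cV = \bigoplus_{i = 0}^N \cO_X(a_i)\). The differentials \(d y_i\) define an exact sequence
\[
0 \rightarrow \cT \rightarrow \cV \rightarrow \cQ \rightarrow 0, \qquad c_1(\cQ) = b H.
\]
Let \(X^{\circ}\) be the open subset on which \(\cT\) is a subbundle of \(\cV\). Its complement has codimension at least 2. We call a line \emph{good} if it meets \(X^{\circ}\).
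\end{notation}

We have \(N \geqslant n\) and \(b = \kappa + (N - n) + \sum (a_i - 1)\). Together with the bound on \(n\) this gives
\begin{equation}\label{equation:bounds}
a_i \leqslant b, \qquad \kappa \leqslant b, \qquad n > 4 \kappa, \qquad r - 2 \geqslant 2 b + \kappa + 1.
\end{equation}
By Theorem~\ref{theorem:barth} all classes in \(H^{2 j}(X)\) with \(j \leqslant b + 1\) are standard.

Consider a family of lines over a variety \(S\) whose marked points lie in \(X^{\circ}\). The map \(\cT \rightarrow \cV\) remains injective on each of these lines, so \(p^* \cQ\) is flat over \(S\). The sheaves \(\cQ(-1)\) and \(\cQ(-2)\) have no \(H^1\) on a line, being quotients of \(\cV(-1)\) and \(\cV(-2)\). Hence
\[
\cN = q_* (\cQ(-\sigma))
\]
is a vector bundle of rank \(b\), compatible with base change. For \(S = K_x\) it can be thought of as the normal bundle of the space of lines through \(x\).

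Define a polynomial \(F(v) = \sum_{j = 0}^n F_j v^j\) by \(F_j = (\ch_j(\cQ) \cdot H^{n - j}) / H^n\).

\begin{proposition}\label{proposition:roots}
There exist integers \(\rho_1, \ldots, \rho_b\) with \(1 \leqslant \rho_i \leqslant b\) such that
\begin{equation}\label{equation:F}
F(v) \equiv F(0) + (1 - e^{-v}) \sum_{i = 1}^b e^{\rho_i v} \pmod{v^{r - 1}}.
\end{equation}
For a general point \(x\) the bundle \(\cN\) on \(K_x\) has total Chern class \(\prod (1 + \rho_i \psi)\).
\end{proposition}

\begin{proof}
The idea is to let the marked point move along a curve. Choose a complete curve \(\Gamma \subset X^{\circ}\) through a general point \(x\). Let \(S\) be a resolution of a component of \(\Gamma \times_X \cU\) containing a component of \(K_x\). Then \(\dim(S) = r - 1\), and with \(v = u + \psi\) we have \(u^2 = 0\) and \(u v^{r - 2} > 0\). Hence a polynomial in \(\QQ[u, v] / (u^2)\) of degree at most \(r - 2\) is determined by its intersection numbers on \(S\) with polynomials in \(u\) and \(v\).

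\emph{Step 1.} By the Grothendieck--Riemann--Roch theorem we have
\begin{equation}\label{equation:chN}
\ch(\cN) = q_* \left( \ch(\cQ) \, e^{-\sigma} \td(T_q) \right).
\end{equation}
The classes \(\ch_j(\cQ)\) are standard for \(j \leqslant b + 1\). So by Lemma~\ref{lemma:GRR} we can write \(c_j(\cN) = \gamma_j v^j + \gamma'_j u v^{j - 1}\) for \(1 \leqslant j \leqslant b\). Using a companion matrix, choose \(b \times b\) matrices \(M\) and \(M'\) with
\[
\det(1 + t (M + \varepsilon M')) \equiv 1 + \sum_{j = 1}^b (\gamma_j + \varepsilon \gamma'_j) t^j \pmod{\varepsilon^2}.
\]
Since \(\cN\) has rank \(b\), Newton's identities give, in all degrees,
\[
\ch(\cN) = G(v) + u G_1(v), \qquad G(v) = \tr(e^{v M}), \quad G_1(v) = \tr(M' e^{v M}).
\]
Let \(\rho_1, \ldots, \rho_b \in \CC\) be the eigenvalues of \(M\), so that \(G(v) = \sum e^{\rho_i v}\). Put \(\partial = d / d v\). Both \(G\) and \(G_1\) are annihilated by \(\prod (\partial - \rho_i)\).

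\emph{Step 2.} The map \(p_*\) takes any polynomial in \(H\), \(u\), and \(\sigma\) to a standard class. Indeed, \(p_*(1)\) and \(p_*(u)\) have degrees \(2 \kappa - 2\) and \(2 \kappa\). A multiple of \(\sigma\) is sent to a class supported on \(\Gamma\), and such a class is standard because \(H^{2 n - 2}(X)\) has rank 1.

The classes \(v = H - \sigma\) and \(c_1(T_q) = 2 \sigma + \psi\) are such polynomials. So the intersection numbers of~\eqref{equation:chN} with polynomials in \(u\) and \(v\) do not change if we replace \(\ch(\cQ)\) by \(F(H)\). By Lemma~\ref{lemma:GRR} the identity
\[
(1 - e^{u - v}) (G(v) + u G_1(v)) = F(v) - F(0) - b u
\]
holds in \(\QQ[[u, v]] / (u^2)\) in degrees at most \(r - 2\). Setting \(u = 0\), we get~\eqref{equation:F}. The coefficient of \(u\) gives
\begin{equation}\label{equation:G}
(e^v - 1) G_1(v) \equiv G(v) - b e^v \pmod{v^{r - 2}}.
\end{equation}

\emph{Step 3.} The difference of the two sides of~\eqref{equation:G} is annihilated by the operator
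\[
(\partial - 1) \prod_{i = 1}^b (\partial - \rho_i)(\partial - \rho_i - 1)
\]
of order \(2 b + 1 \leqslant r - 2\). Hence~\eqref{equation:G} is an equality of entire functions. Evaluating it at \(v = 2 \pi \sqrt{-1} \, k\), we find that \(\sum_i \exp(2 \pi \sqrt{-1} \, k \rho_i) = b\) for all \(k \in \ZZ\). By linear independence of characters all \(\rho_i\) are integers.

\emph{Step 4.} On \(K_x\) we have \(u = 0\), and~\eqref{equation:F} and~\eqref{equation:chN} give \(c(\cN) = \prod (1 + \rho_i \psi)\). The bundle \(\cN\) is a quotient of \(q_*(\cV(-\sigma))\), which is an iterated extension of line bundles \(\cO(l \psi)\) with \(l \geqslant 1\). So \(\cN \otimes \cO(-\rho \psi)\) is ample for any integer \(\rho \leqslant 0\). As \(b \leqslant \dim(K_x)\), its top Chern class \(\prod (\rho_i - \rho) \psi^b\) is non-zero by~\cite{BG71}. Thus \(\rho_i \geqslant 1\).

Now~\eqref{equation:G} reads
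\(
G_1(v) = \sum_i \sum_{l = 1}^{\rho_i - 1} e^{l v}.
\)
Since \(\prod (\partial - \rho_i)\) annihilates \(G_1\), all the numbers \(1, 2, \ldots, \rho_i\) are eigenvalues of \(M\). Hence \(\rho_i \leqslant b\).
\end{proof}

\begin{notation}
Put \(n_l = \vert \{i \mid \rho_i = l\} \vert\), and
\[
m_0 = n_1 - \rank(\cQ), \qquad m_j = \vert \{i \mid a_i = j\} \vert - n_j + n_{j + 1} \quad \text{for } j \geqslant 1.
\]
Then \(m_j = 0\) for \(j > b\), and
\begin{equation}\label{equation:count}
n_l = \vert \{i \mid a_i \geqslant l\} \vert - \sum_{j \geqslant l} m_j \quad \text{for } l \geqslant 1.
\end{equation}
\end{notation}

For a weighted complete intersection, \(m_j\) is the number of weights equal to \(j\) minus the number of degrees equal to \(j\).

\begin{corollary}\label{corollary:RR}
We have \(\sum j m_j = r\), and the polynomial
\[
\Delta(k) = \chi(\cT(-k)) - \sum_{j = 0}^b m_j \chi(\cO_X(j - k))
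\]
has degree less than \(2 \kappa\).
\end{corollary}

\begin{proof}
Put \(\delta = \ch(\cT) - \sum m_j e^{j H}\). By~\eqref{equation:F} we have \(\delta_j \cdot H^{n - j} = 0\) for \(j \leqslant r - 2\). The case \(j = 1\) is the first assertion.

By the Riemann--Roch theorem it remains to show that \(\delta_j \cdot \td_i(X) \cdot H^{n - i - j} = 0\) for \(i + j \leqslant n - 2 \kappa\). In this range \(j \leqslant r - 2\), and by Theorem~\ref{theorem:barth} one of the classes \(\delta_j\) and \(\td_i(X)\) is standard. In the first case \(\delta_j = 0\). In the second case the product is a multiple of \(\delta_j \cdot H^{n - j} = 0\).
\end{proof}

\section{Resolution of the Atiyah bundle by line bundles}\label{section:resolution}

We kill the cohomology of the negative twists of \(\cT\) by line bundles, in the manner of Horrocks~\cite{Hor64}, and keep track of the splitting type on good lines.

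\begin{definition}\label{definition:monad}
Let \(0 \leqslant k < r\). A \emph{\(k\)-monad} consists of an extension of vector bundles
\(
0 \rightarrow \cT \rightarrow \cE \rightarrow \cB \rightarrow 0
\)
and a morphism \(\cA \rightarrow \cE\) with cokernel \(\cC\), subject to the following conditions.
\begin{enumerate}
\item We have \(\cA = \bigoplus_{k < j < r} \cO_X(j)^{\alpha_j}\) and \(\cB = \bigoplus_{k \leqslant j < r} \cO_X(j)^{\beta_j}\), where \(\alpha_j - \beta_j = m_j\) for \(j > k\).
\item Along every good line \(\ell\) the morphism \(\cA \rightarrow \cE\) is the inclusion of a subbundle, and \(H^0(\ell, \cC(-k - 1)) = 0\).
\end{enumerate}
A \(k\)-monad is \emph{reduced} if \(\beta_k = 0\).
\end{definition}

\begin{remark}\label{remark:monad}
On a good line \(\cC(-k)\) is a sum of line bundles of non-positive degrees. So a section of \(\cC(-k)\) on a good line is determined by its value at any one point.

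The locus where \(\cA \rightarrow \cE\) is not a subbundle misses all lines through a point of \(X^{\circ}\). By Corollary~\ref{corollary:meeting} it has dimension less than \(\kappa\), hence codimension at least 3. Thus \(\cA \rightarrow \cE\) is injective, the sheaf \(\cC\) is reflexive, and sections of \(\cC(-k)\) extend from \(X^{\circ}\) to \(X\).
\end{remark}

\subsection{Extension of sections from a line}

Fix a \(k\)-monad with \(k \geqslant 1\). Since \(\Ext^1(\cB, \cV) = 0\), the map \(\cT \rightarrow \cV\) extends to \(\cE\). We get an exact sequence
\[
0 \rightarrow \cE \rightarrow \cF \rightarrow \cQ \rightarrow 0, \qquad \cF = \cV \oplus \cB,
\]
which remains exact on good lines. Let \(\cF_{< k}\) be the sum of the summands of \(\cF\) of degree less than \(k\). There are no non-zero maps \(\cA \rightarrow \cF_{< k}\), so we have a morphism \(\cC \rightarrow \cF_{< k}\). A section of \(\cC(-k)\) on a line always has zero image in \(\cF_{< k}(-k)\).

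The rank of \(\cC\) is comparable to \(n\), and a direct count would give about \(k n\) conditions for a vector to extend along a line. The next lemma reduces this number to \(b\).

\begin{lemma}\label{lemma:obstruction}
Let \(y \in X^{\circ}\), and let \(S \rightarrow K_y\) be a morphism from a projective variety. Let \(\tau\) be a section of \(q \colon P_S \rightarrow S\), and let \(w\) be a section of \(\tau^* \cC(-k)\) with zero image in \(\tau^* \cF_{< k}(-k)\). Denote by \(S(w)\) the set of points \(s \in S\) such that \(w(s)\) extends to a section of \(\cC(-k)\) on the line \(q^{-1}(s)\).
\begin{enumerate}
\item The set \(S(w)\) is the zero locus of a section of a vector bundle of rank at most \(b\).
\item If \(\tau\) is disjoint from \(\sigma\), the class \(\psi\) is ample on \(S\), and \(\dim(S) \geqslant b\), then \(S(w) \neq \varnothing\).
\end{enumerate}
\end{lemma}

\begin{proof}
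Put \(D = k \sigma + \tau\). On the fibres of \(q\) the bundle \(\cC(-D)\) has no \(H^0\), and \(\cA(-D)\) has no \(H^1\). Hence \(R^1 q_* \cC(-D) = R^1 q_* \cE(-D)\) is a vector bundle compatible with base change. Since \(k H = k \sigma + k \psi\), the coboundary of \(w\) is a section
\[
\delta(w) \in H^0(S, R^1 q_* \cE(-D) \otimes \cO(-k \psi)).
\]
Its zero locus is \(S(w)\).

Consider the morphism of complexes in degrees 0 and 1
\[
\cE(-D) \simeq [\cF(-D) \rightarrow \cQ(-D)] \longrightarrow \cD = [\cF(-D) \rightarrow \cQ(-\sigma - \tau)].
\]
The sheaf \(\cQ\) is locally free along \(\sigma\). So on each fibre of \(q\) this morphism is injective, and its cokernel is a skyscraper sheaf placed in degree 1. It therefore induces an isomorphism on \(H^0\) and an injection on \(H^1\). In particular, on each fibre the kernel of \(H^0(\cF(-D)) \rightarrow H^0(\cQ(-\sigma - \tau))\) equals \(H^0(\cE(-D)) = H^0(\cA(-D))\), which has constant dimension. We obtain an exact sequence of vector bundles
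\begin{equation}\label{equation:obstruction}
0 \rightarrow q_* \cA(-D) \rightarrow q_* \cF(-D) \rightarrow q_* \cQ(-\sigma - \tau) \rightarrow \cG \rightarrow 0,
\end{equation}
where \(\cG\) is the kernel of the surjection of vector bundles \(R^1 q_* \cD \rightarrow R^1 q_* \cF(-D)\). The third term has rank \(b - \rank(\cQ)\), so \(\rank(\cG) \leqslant b\).

We have \(R^1 q_* \cF(-D) = R^1 q_* \cF_{< k}(-D)\). By the assumption on \(w\), the class \(\delta(w)\) maps to zero in the twist of this bundle. So it defines a section of \(\cG \otimes \cO(-k \psi)\). The injectivity on \(H^1\) shows that the zero locus of this section is still \(S(w)\). This proves (1).

For (2) we compute Chern classes, after pulling back to a resolution of \(S\). Note that \(\psi^b \neq 0\) there. Now \(\tau \sim H\), so \(q_* \cO(j H - D)\) has Chern roots \(l \psi\) with \(k \leqslant l < j\). Hence in the difference \(q_* \cF(-D) - q_* \cA(-D)\) the root \(l \psi\), where \(l \geqslant k\), has multiplicity
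\[
\vert \{i \mid a_i > l\} \vert + \sum_{j > l} (\beta_j - \alpha_j) = n_{l + 1}
\]
by~\eqref{equation:count}. Next we apply Lemma~\ref{lemma:GRR} to \(f(H) = F(H) e^{-H}\) and use~\eqref{equation:F}. In degrees at most \(b\) this gives
\[
\ch(q_* \cQ(-\sigma - \tau)) = \sum_{i = 1}^b e^{(\rho_i - 1) \psi} - \rank(\cQ).
\]
So all roots \(l \psi\) with \(l \geqslant k\) cancel in~\eqref{equation:obstruction}, and
\[
c(\cG) = \prod_{2 \leqslant \rho_i \leqslant k} (1 + (\rho_i - 1) \psi).
\]
Since \(\psi^b \neq 0\), the number of factors is at most \(\rank(\cG)\). Thus the Chern roots of \(\cG\) are of the form \(l \psi\) with \(0 \leqslant l < k\). The top Chern class of \(\cG \otimes \cO(-k \psi)\) is then non-zero, and every section of this bundle has a zero.
\end{proof}

The following proposition is the heart of the proof. It is in the spirit of the splitting theorem of Andreatta and Wi\'sniewski~\cite{AW01}, but here the splitting type is not assumed to be constant.

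\begin{proposition}\label{proposition:extension}
For every good line \(\ell_0\) the restriction map \(H^0(X, \cC(-k)) \rightarrow H^0(\ell_0, \cC(-k))\) is bijective.
\end{proposition}

\begin{proof}
Mark a point of \(\ell_0\) whose image \(y\) lies in \(X^{\circ}\). By Remark~\ref{remark:monad} a global section which vanishes on \(\ell_0\) vanishes on all lines through \(y\). These lines sweep out a subvariety of dimension at least \(\kappa\). By Corollary~\ref{corollary:meeting} every point of \(X^{\circ}\) is joined to this subvariety by a line, so the section is zero. This proves injectivity. Now let \(w_0 \in H^0(\ell_0, \cC(-k))\).

\emph{Step 1: extension to a large cone.} Apply Lemma~\ref{lemma:obstruction}(1) to a component of \(K_y\) containing \(\ell_0\), with \(\tau = \sigma\) and the constant section \(w_0(y)\). We get an irreducible subvariety \(Z \subset K_y\) such that \(w_0(y)\) extends along each line of \(Z\), and
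\[
\dim(Z) \geqslant r - 2 - b \geqslant b + \kappa.
\]
The coboundary of \(w_0(y)\) vanishes on the reduced variety \(Z\), so these extensions form a section \(w\) of \(p^* \cC(-k)\) on \(P_Z\). Let \(Y \subset P_Z\) be a component of the preimage of a very ample divisor not containing \(y\). Then \(\dim(Y) = \dim(Z)\), the map \(Y \rightarrow X\) is finite, and \(p(Y) \neq X\).

\emph{Step 2: the section reaches a general point.} Let \(x \in X^{\circ} \setminus p(Y)\). By Corollary~\ref{corollary:meeting} the scheme \(P_x \times_X Y\) is not empty. Let \(S\) be one of its components. Then \(\dim(S) \geqslant \dim(Y) - \kappa \geqslant b\), and \(S\) is finite over \(Y\) by Lemma~\ref{lemma:psi}. The tautological section \(\tau\) of \(P_S\) is disjoint from \(\sigma\), so \(\psi = \tau^* H\) is ample on \(S\). By Lemma~\ref{lemma:obstruction}(2) there exist a point \(z \in Y\) and a line from \(x\) to \(p(z)\) along which \(w(z)\) extends.

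\emph{Step 3: a multisection.} Consider all triples which consist of a line with marked point in \(X^{\circ}\), a second point on this line, and a point \(z \in Y\) having the same image in \(X\) as the second point. They form a scheme which is proper over \(X^{\circ}\). Let \(\Sigma\) be the set of triples for which \(w(z)\) extends along the line. As before, \(\Sigma\) is the zero locus of a coboundary, and the extensions depend algebraically on the point of \(\Sigma\).

Evaluating the extension at the marked point, we get a morphism from \(\Sigma\) to the total space of the vector bundle \(\cC(-k) \vert_{X^{\circ}}\). Its image is proper and affine over \(X^{\circ}\), hence finite. By Step 2 the image has an irreducible component \(L\) which maps onto \(X^{\circ}\).

\emph{Step 4: the multisection is a section.} Let \(B \subset X\) be a reduced divisor such that \(L\) is an \'etale covering over \(X^{\circ} \setminus B\). By Lemma~\ref{lemma:lines}(4) there is a line \(\ell\) which lies in \(X^{\circ}\) and is transversal to \(B\). It meets every component of \(B\), since \(\Pic(X) = \ZZ H\).

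On \(\ell\) the bundle \(\cC(-k)\) is the sum of a trivial bundle and negative line bundles. Any complete irreducible curve in its total space is a constant section of the trivial summand. Hence the covering is trivial over \(\ell \setminus B\), and small loops around the components of \(B\) have trivial monodromy. These loops normally generate \(\pi_1(X^{\circ} \setminus B)\), because \(X\), and hence \(X^{\circ}\), is simply connected. So the finite morphism \(L \rightarrow X^{\circ}\) is birational, and thus an isomorphism. By Remark~\ref{remark:monad} it defines a section \(\widetilde{w} \in H^0(X, \cC(-k))\).

Finally, take a triple in \(\Sigma\) lying over \(L\). On its line the extension of \(w(z)\) agrees with \(\widetilde{w}\) at the marked point, hence everywhere. So \(\widetilde{w}\) and \(w\) agree at \(z\), and then on the fibre of \(P_Z\) through \(z\). Therefore \(\widetilde{w}(y) = w_0(y)\), and \(\widetilde{w} \vert_{\ell_0} = w_0\).
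\end{proof}

\subsection{The descending induction}

\begin{lemma}\label{lemma:top}
We have \(H^i(X, \cT(-k)) = 0\) for all \(i\) and \(b < k < r\). Consequently, the polynomial \(\Delta\) of Corollary~\ref{corollary:RR} is zero.
\end{lemma}

\begin{proof}
Since \(a_i < k\), the bundle \(\cT(-k) \subset \cV(-k)\) has no sections on \(X\) or on good lines. By~\eqref{equation:nakano} it remains to show that \(h = h^1(X, \cT(-k))\) is zero.

Let \(\cE\) be the universal extension of \(\cB = \cO_X(k)^h\) by \(\cT\), so that \(H^0(X, \cE(-k)) = 0\). With \(\cA = 0\) this is a \(k\)-monad. By Proposition~\ref{proposition:extension} the bundle \(\cE(-k)\) has no sections on good lines. For a general point \(x\) consider the morphism
\[
\cO(k \psi)^h = q_* \cF(-k \sigma) \rightarrow q_* \cQ(-\sigma) = \cN
\]
on \(K_x\). Its kernel at the point corresponding to a line \(\ell\) is \(H^0(\ell, \cE(-k \sigma)) = 0\). If \(h > 0\), then \(\cN \otimes \cO(-k \psi)\) has a nowhere vanishing section, so \(\prod (\rho_i - k) \psi^b = 0\). This is impossible, since \(\rho_i \leqslant b < k\).

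For \(b < k < r\) and \(0 \leqslant j \leqslant b\) we also have \(\chi(\cO_X(j - k)) = 0\). So \(\Delta\) has at least \(r - 1 - b \geqslant 2 \kappa\) zeros, and it vanishes identically.
\end{proof}

\begin{proposition}\label{proposition:resolution}
There exists an exact sequence \(0 \rightarrow \cT \rightarrow \cA \rightarrow \cB \rightarrow 0\), where \(\cA\) and \(\cB\) are direct sums of line bundles of positive degrees.
\end{proposition}

\begin{proof}
The choice \(\cA = \cB = 0\) is a reduced \(b\)-monad. Given a reduced \(k\)-monad with \(1 \leqslant k \leqslant b\), we construct a reduced \((k - 1)\)-monad.

The bundles \(\cA(-k)\) and \(\cB(-k)\) have no higher cohomology. Hence \(H^1(X, \cC(-k)) = H^1(X, \cE(-k))\), and by~\eqref{equation:nakano} we have \(H^i(X, \cC(-k)) = 0\) for \(i \geqslant 2\). Put \(\alpha_k = h^0(X, \cC(-k))\) and \(\beta_k = h^1(X, \cC(-k))\). By Lemma~\ref{lemma:top},
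\begin{equation}\label{equation:euler}
\alpha_k - \beta_k = \chi(\cT(-k)) - \sum_{j > k} m_j \chi(\cO_X(j - k)) = \sum_{j = 0}^k m_j \chi(\cO_X(j - k)) = m_k.
\end{equation}

Let \(\cE'\) be the universal extension of \(\cO_X(k)^{\beta_k}\) by \(\cE\). It is an extension of \(\cB' = \cB \oplus \cO_X(k)^{\beta_k}\) by \(\cT\). The sheaf \(\cC' = \cE' / \cA\) is an extension of \(\cO_X(k)^{\beta_k}\) by \(\cC\). So these data form a \(k\)-monad, and \(H^0(X, \cC'(-k)) = H^0(X, \cC(-k))\).

Lift a basis of this space to \(\cE'(-k)\). We get a morphism \(\cA' = \cA \oplus \cO_X(k)^{\alpha_k} \rightarrow \cE'\). By Proposition~\ref{proposition:extension}, on every good line the chosen sections form a basis of the trivial part of \(\cC'(-k)\). So along such a line \(\cA'\) is a subbundle of \(\cE'\), and \((\cE' / \cA')(-k)\) has no sections on it. In view of~\eqref{equation:euler}, the triple \((\cA', \cE', \cB')\) is a reduced \((k - 1)\)-monad.

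We end with a reduced \(0\)-monad. For it \(c_1(\cC) = (r - \sum j m_j) H = 0\). Since \(X\) is Fano, there is a morphism \(f \colon \PP^1 \rightarrow X^{\circ}\) with \(f^* T_X\) ample (see~\cite[II.3.7, IV.3.7, V.2.13]{Kol96}). The extension \(f^* \cT\) of \(f^* T_X\) by \(\cO\) does not split, because \(\deg(f^* H) \neq 0\). A quotient line bundle of \(f^* \cT\) of non-positive degree would split it, so \(f^* \cT\) is ample. Then \(f^* \cE\) and its quotient \(f^* \cC\) are ample too. As \(\deg(f^* \cC) = 0\), the sheaf \(\cC\) has rank 0. Being reflexive, it vanishes, and \(\cA \simeq \cE\).
\end{proof}

\subsection{Proofs of the main results}\label{subsection:proofs}

\begin{proof}[Proof of Theorem~\ref{theorem:weighted}]
Put \(R = R(X)\) and \(\Omega = \bigoplus_k H^0(X, \cT^{\vee}(k))\). Dualise the sequence of Proposition~\ref{proposition:resolution}. Since line bundles on \(X\) have no \(H^1\), we get a graded free resolution \(0 \rightarrow M_1 \rightarrow M_0 \rightarrow \Omega \rightarrow 0\), with \(M_0\) generated in positive degrees. The differential \(R \rightarrow \Omega\) and the contraction \(\Omega \rightarrow R\) with the Euler vector field satisfy the hypotheses of Proposition~\ref{proposition:criterion}. So \(R\) is the quotient of a weighted polynomial ring by a regular sequence, and \(X = \Proj(R)\) is a weighted complete intersection.

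The group \(\CC^*\) acts freely on the punctured cone. Hence \(X\) misses every coordinate stratum whose weights have a common divisor. In particular, no coordinate hyperplane is such a stratum, since each of them meets \(X\). Thus the ambient weighted projective space is well-formed, and \(X\) is disjoint from its singular locus.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:main}]
Apply Theorem~\ref{theorem:weighted} to the sections given by Corollary~\ref{corollary:sections}. The number \(2 b + 2 \kappa + 2\) equals \(6 \kappa + 4\) in the first case, and \(8 \kappa + 4\) in the second.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:deformations}]
In (1) every fibre has second Betti number 1, so its anticanonical class is a positive multiple of the relative polarisation. Thus all fibres are Fano varieties, and they have the same index and the same value of \(\chi(H) = h^0(H) \geqslant n + 1\). Their coindex is \(\sum (d_j - 1)\), and Theorem~\ref{theorem:main} applies.

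For (2), deform \(X\) to a general weighted complete intersection with the same weights and degrees. By~\cite[Proposition~2.9]{PS20} the latter is isomorphic to a well-formed weighted complete intersection which is not an intersection with a linear cone. Its codimension is positive, so its variance is less than \(\coind(X)\). A series or a semi-series contains at most one family of given dimension and coindex, and we conclude by Theorem~\ref{theorem:series}.
\end{proof}

\appendix

\section{A criterion for graded complete intersections}\label{section:criterion}

Avramov and Herzog~\cite{AH94} proved that a positively graded algebra in characteristic zero is a complete intersection if its module of K\"ahler differentials has finite projective dimension. We need a variant for a module which is not known in advance to be that of K\"ahler differentials. The proof borrows their use of the Euler derivation.

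\begin{proposition}\label{proposition:criterion}
Let \(R\) be a finitely generated non-negatively graded domain with \(R_0 = \CC\). Let \(\Omega\) be a graded \(R\)-module with a finite graded free resolution \(0 \rightarrow M_1 \rightarrow M_0 \rightarrow \Omega \rightarrow 0\), where \(M_0\) is generated in positive degrees. Assume that there exist a derivation \(d \colon R \rightarrow \Omega\) and a homomorphism \(\epsilon \colon \Omega \rightarrow R\), both of degree \(0\), such that \(\epsilon(d z) = \deg(z) z\) for all homogeneous \(z\). Then \(R\) is a complete intersection.
\end{proposition}

\begin{proof}
Write \(R = P / I\), where \(P = \CC[z_0, \ldots, z_m]\) is a weighted polynomial ring with irrelevant ideal \(\mathfrak{n}\), and \(I \subset \mathfrak{n}^2\). Let \(f_1, \ldots, f_c\) be minimal homogeneous generators of \(I\).

Lift \(M_0\) to a graded free \(P\)-module \(\widetilde{M}_0\), and lift the composition \(M_0 \rightarrow \Omega \rightarrow R\) to a graded map \(\widetilde{\epsilon} \colon \widetilde{M}_0 \rightarrow \mathfrak{n}\). The map \(\widetilde{\epsilon}\) sends any lift of an element of \(M_1\) into \(I\), and it sends \(I \widetilde{M}_0\) into \(\mathfrak{n} I\). So it induces an \(R\)-linear map \(\beta \colon M_1 \rightarrow I / \mathfrak{n} I\).

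Choose homogeneous elements \(e_i \in M_0\) which map to \(d z_i\), and put
\[
g_j = \sum_{i = 0}^m \frac{\partial f_j}{\partial z_i} e_i \in M_1.
\]
The partial derivatives of \(f_j\) lie in \(\mathfrak{n}\), so Euler's formula gives \(\beta(g_j) = \deg(f_j) f_j\) modulo \(\mathfrak{n} I\). Hence the \(g_j\) are linearly independent in \(M_1 / \mathfrak{n} M_1\), and they form part of a basis of the free module \(M_1\).

It follows that the gradients of \(f_1, \ldots, f_c\) are linearly independent over \(R\). The rank of the Jacobian matrix over the field of fractions of \(R\) is the height of \(I\). So \(c\) equals this height, and \(f_1, \ldots, f_c\) is a regular sequence.
\end{proof}

\end{document}
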